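\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{Double scaling limits in random matrix models\\ under sharp regularity conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the double scaling limit of the eigenvalue correlation kernel of a unitary ensemble is universal at interior points and edge points where the equilibrium density vanishes to any real order $\alpha>0$. The potential need not be differentiable, and nothing is assumed about the rest of the support. At an interior point we only need a modulus of continuity $o(|\log r|^{-\alpha})$, and the result fails if $o$ is replaced by $O$. For $\alpha=2$ this extends theorems of Claeys and Kuijlaars and of Shcherbina. For $\alpha=2k$ the limit is built from the $k$th member of the Painlev\'e II hierarchy.

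The proof uses equilibrium measures and Hardy spaces. We show that the rescaled spaces of weighted polynomials converge to an intersection of two twisted Hardy spaces. No steepest descent analysis is involved.
\end{abstract}

\section{Introduction}

Let $V:\R\to\R$ be continuous, with
\begin{equation}\label{growth}
V(x)/\log(1+x^2)\to+\infty\qquad\text{as }|x|\to\infty .
\end{equation}
The eigenvalues of an $n\times n$ Hermitian matrix with distribution $Z_{n,N}^{-1}e^{-N\Tr V(M)}dM$ form a determinantal process. Its kernel $K_{n,N}$ is the kernel of the orthogonal projection of $L^2(\R)$ onto the weighted polynomials $Pe^{-NV/2}$, $\deg P<n$. When $n/N\to1$, the eigenvalues are asymptotically distributed according to the equilibrium measure $\mu$, which minimizes
\[
\iint\log\frac1{|x-y|}\,d\mu(x)d\mu(y)+\int V\,d\mu
\]
over probability measures on $\R$. We write $S=\supp\mu$, and $\psi$ for the density of $\mu$ where there is one.

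For real analytic $V$, the local limit of $K_{n,n}$ is the sine kernel where $\psi>0$ and the Airy kernel at a square root edge \cite{DKMVZ}. At these regular points analyticity has been weakened considerably, see \cite{PS,MM,LL1,LL2}. For a fixed orthogonality measure, necessary and sufficient conditions are known \cite{ELW}.

At singular points the limit is expected to depend only on the order to which $\psi$ vanishes. Bleher and Its \cite{BI} found the double scaling limit at a quadratic interior zero for the quartic potential. Claeys and Kuijlaars \cite{CK} proved that this limit is universal for real analytic $V$. A spectral singularity was added in \cite{CKV}, and edges with exponent $5/2$ were treated in \cite{CV}. For analytic $V$ and $n=N$, a universal limit exists at singular points of every order \cite[Proposition 1.7]{CKLW}. That result does not identify the kernel. At an interior zero of order $2k$, Bleher and Eynard \cite{BE} predicted that it comes from the Painlev\'e II hierarchy.

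The only universality result known to us at such a zero without analyticity is due to Shcherbina \cite{Sh}. She treats a quadratic zero at the origin when $V$ is even, $V^{(6)}\in L^2$ near $S$, the support is one interval, and there are no other singular points.

We recall the Painlev\'e kernels. For an integer $k\ge1$ and $s\in\R$, let
\begin{equation}\label{thetak}
\theta(\zeta)=\frac{4^k}{2k+1}\zeta^{2k+1}+s\zeta .
\end{equation}
Let $\Sigma_1$ consist of the rays $\arg\zeta=\frac{\pi}{4k+2}$ and $\arg\zeta=\pi-\frac{\pi}{4k+2}$, and let $\Sigma_2$ be its complex conjugate. Both are oriented from left to right. Consider the following Riemann--Hilbert problem for a $2\times2$ matrix $\Psi$.
\begin{itemize}
\item[(a)] $\Psi$ is analytic off $\Sigma_1\cup\Sigma_2$ and bounded near $0$.
\item[(b)] $\Psi_+=\Psi_-\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ on $\Sigma_1$, and $\Psi_+=\Psi_-\left(\begin{smallmatrix}1&-1\\0&1\end{smallmatrix}\right)$ on $\Sigma_2$.
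\item[(c)] $\Psi(\zeta)\,\mathrm{diag}(e^{i\theta(\zeta)},e^{-i\theta(\zeta)})=I+O(1/\zeta)$ as $\zeta\to\infty$.
\end{itemize}
It is solvable for every real $s$, and it is the problem attached to the Hastings--McLeod type solution of the $k$th equation of the Painlev\'e II hierarchy. See \cite[Section 2]{CCG} with $\varrho=1$ and $\tau_j=0$; the jumps are constant, so the contours used there can be moved to our rays. Let $\Phi=(\Phi_1,\Phi_2)^T$ be the entire continuation of the first column of $\Psi$ from the sector above $\Sigma_1$, and put
\begin{equation}\label{Kk}
K^{(k)}(u,v;s)=\frac{\Phi_1(v)\Phi_2(u)-\Phi_2(v)\Phi_1(u)}{2\pi i(u-v)} .
\end{equation}
For $k=1$ this is the kernel $K^{crit}$ of \cite{BI,CK}.

\section{Statement of results}

We write $U[\nu](z)=\int\log|z-y|\,d\nu(y)$. There is a constant $\ell$ such that
\[
Q:=\tfrac12V-U[\mu]-\ell
\]
is nonnegative on $\R$ and zero on $S$. Let $S^*=\{Q=0\}$. The notation $f\asymp g$ means that $f/g$ lies between two positive constants.

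Fix $\alpha>0$ and $c_\pm>0$. We consider two kinds of points $x^*$.
\begin{itemize}
\item[(I)] \emph{Interior point.} Near $x^*$ the measure $\mu$ has a density $\psi(x)\asymp|x-x^*|^\alpha$, and as $h\downarrow0$,
\[
\pi\mu([x^*-h,x^*])\sim\frac{c_-h^{\alpha+1}}{\alpha+1},\qquad
\pi\mu([x^*,x^*+h])\sim\frac{c_+h^{\alpha+1}}{\alpha+1}.
\]
\item[(E)] \emph{Right edge.} The conditions of (I) hold to the left of $x^*$, and $Q(x^*+h)\sim c_+h^{\alpha+1}/(\alpha+1)$ as $h\downarrow0$.
\end{itemize}
For example, (I) holds if $\pi\psi(x)\sim c_\pm|x-x^*|^\alpha$ as $x\to x^*\pm$. Put
\[
\kappa=1,\ \gamma=\alpha\ \text{ in case (I)},\qquad \kappa=\tfrac12,\ \gamma=2\alpha+1\ \text{ in case (E)},
\]
and
\begin{equation}\label{scales}
\ep=N^{-1/(\alpha+1)},\qquad m=\ep^{-\kappa}=N^{1/(\gamma+1)} .
\end{equation}
Our only regularity assumption is that, on each compact interval, the modulus of continuity $\Omega$ of $V$ satisfies
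\begin{equation}\label{reg}
\Omega(r)=o\big((\log1/r)^{-\gamma}\big)\qquad\text{as }r\downarrow0 .
\end{equation}
Every locally H\"older continuous $V$ qualifies.

To describe the limits, let $H^2_\pm\subset L^2(\R)$ be the Hardy spaces of the half-planes $\C_\pm$. For a real measurable function $\theta$ put
\[
\cN(\theta)=\{F\in L^2(\R): Fe^{i\theta}\in H^2_+,\ Fe^{-i\theta}\in H^2_-\}.
\]
Let $s\in\R$. In case (I) define
\[
\theta_s(u)=\pm\frac{c_\pm|u|^{\alpha+1}}{\alpha+1}+su\quad(\pm u\ge0),\qquad W_s=0 .
\]
In case (E) define
\begin{align*}
\theta_s(u)&=-\frac{c_-|u|^{\alpha+1}}{\alpha+1}-2s|u|^{1/2},& W_s(u)&=0&&(u\le0),\\
\theta_s(u)&=0,& W_s(u)&=\frac{c_+u^{\alpha+1}}{\alpha+1}-2su^{1/2}&&(u>0).
\end{align*}
We show in Section 4 that $\cH_s=e^{-W_s}\cN(\theta_s)$ is a nonzero closed subspace of $L^2(\R)$ with a reproducing kernel $\K_s(u,v)$. Note that a dilation $f(u)\mapsto b^{1/2}f(bu)$ changes the parameters by
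\begin{equation}\label{dilation}
(c_\pm,s)\mapsto(b^{\alpha+1}c_\pm,\,b^\kappa s).
\end{equation}

Finally, let $\mu_t$ be the equilibrium measure for $V/t$. By Proposition \ref{derivative} the weak limits
\[
\sigma_\pm=\lim_{t\to1\pm}\frac{t\mu_t-\mu}{t-1}
\]
exist, and their densities are asymptotic to $w_\pm|x-x^*|^{\kappa-1}$ as $x\to x^*$ in $S$, with constants $w_\pm>0$.

\begin{theorem}\label{main}
Let $V$ satisfy \eqref{growth} and \eqref{reg}, and let $x^*$ satisfy {\rm(I)} or {\rm(E)}. Let $n,N\to\infty$ with $(n-N)/m\to L\in\R$. Put $s=\pi Lw_+$ if $L\ge0$, and $s=\pi Lw_-$ if $L<0$. Then
\[
\lim\ \ep K_{n,N}(x^*+\ep u,x^*+\ep v)=\K_s(u,v),
\]
uniformly for $u,v$ in compact subsets of $\R$.
\end{theorem}

At an interior zero of even order the result takes the following form.

\begin{theorem}\label{painleve}
Let $k\ge1$ be an integer, and let $V$ satisfy \eqref{growth} and \eqref{reg} with $\gamma=2k$. Suppose that $\mu$ has a density near $x^*$ with $\pi\psi(x)\sim4^kc\,(x-x^*)^{2k}$, where $c>0$. Let $n,N\to\infty$ with $n^{2k/(2k+1)}(n/N-1)\to L\in\R$. Then, with $\lambda_n=(cn)^{1/(2k+1)}$,
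\[
\lim\frac1{\lambda_n}K_{n,N}\Big(x^*+\frac u{\lambda_n},x^*+\frac v{\lambda_n}\Big)=K^{(k)}(u,v;s)
\]
locally uniformly, where $s=\pi Lw_\pm c^{-1/(2k+1)}$ and $\pm$ is the sign of $L$.
\end{theorem}

\begin{remark}
For real analytic $V$, the set $S$ is a finite union of intervals on which $\psi>0$ almost everywhere, and $S^*\setminus S$ is finite \cite{DKM}. By Proposition \ref{derivative}(d), both $\sigma_\pm$ are then the equilibrium measure of the set $S$. So the case $k=1$, where $c=\pi\psi''(x^*)/8$, contains \cite[Theorem 2.1]{CK} with the same constants. In general $S^*$ can be much larger than $S$, which is why two constants $w_\pm$ are needed.

Theorem \ref{main} also applies at the edges of analytic potentials, where $c_+=c_-$. Hence for $c_+=c_-$ the kernel $\K_0$ is, up to a dilation, the Airy kernel when $\alpha=1/2$, and the kernel of \cite{CV} at the critical parameter values when $\alpha=5/2$.
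\end{remark}

One might hope that continuity of $V$ is enough. It is not, and \eqref{reg} is the exact threshold.

\begin{theorem}\label{sharp}
{\rm(a)} For all $\alpha,c_\pm>0$, and in each of the cases {\rm(I)} and {\rm(E)}, there is a potential that satisfies the hypotheses of Theorem \ref{main} with $O$ in place of $o$ in \eqref{reg}, and a point $u\in\R$, such that $\ep K_{n,n}(x^*+\ep u,x^*+\ep u)$ has no limit. In case {\rm(I)} with $\alpha$ an even integer and $c_+=c_-$, this potential is real analytic near $x^*$.

{\rm(b)} Let $V$ satisfy \eqref{growth} and \eqref{reg} with $\gamma=\alpha$, and let $\mu$ have a density $\psi(x)\asymp|x-x^*|^\alpha$ near $x^*$. Then $\ep K_{n,n}(x^*+\ep u,x^*+\ep v)$ converges for all $u,v$ if and only if {\rm(I)} holds for some $c_\pm>0$.
\end{theorem}

We obtain no rate of convergence, and we do not claim that the two-sided bound on $\psi$ is necessary.

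\paragraph{Equilibrium measures.}
The part of the spectrum away from $x^*$ only has to be controlled up to factors $e^{o(m)}$. Such a factor can be cancelled by a polynomial of degree $o(m)$, and a change of $n$ by $o(m)$ does not change $L$. Condition \eqref{reg} gives exactly this accuracy. We use the derivative of $t\mu_t$, studied by Buyarov and Rakhmanov \cite{BR}, and the standard discretization of a measure by its quantiles \cite{To}. From \cite{CK} we take the idea of allowing a negative density near $x^*$.

\paragraph{Hardy spaces.}
Near $x^*$, weighted polynomials belong to a space of the form $\cN(\theta)$, and the main point is that this space depends continuously on $\theta$. Up to a unimodular factor, $\cN(\theta)$ is a Toeplitz kernel, see \cite{MP}. The polynomials $E_n$ of Section 4 are analogues of the sine-type functions used for weighted Paley--Wiener spaces \cite{LS}. Proving universality through normal families and reproducing kernel spaces is an idea of Lubinsky \cite{Lu}, developed for varying weights in \cite{LL1,LL2}. A related strategy for normal matrices appears in \cite{CW}.

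\paragraph{Outline of the rest of the paper.}
Section 3 contains the potential theory and Section 4 the properties of $\cN(\theta)$. In Section 5 we prove that the spaces of weighted polynomials converge. Theorems \ref{main} and \ref{painleve} follow in Section 6, and Theorem \ref{sharp} is proved in Section 7.

\section{Equilibrium Measures}

From now on $x^*=0$. Let $\Sigma=\R$ in case (I) and $\Sigma=(-\infty,0]$ in case (E). Fix $\delta>0$ such that on $[-3\delta,3\delta]$ we have $\psi\asymp|x|^\alpha$ on $\Sigma$ and $Q\asymp x^{\alpha+1}$ off $\Sigma$. Put $I_0=[-\delta/2,\delta/2]$. The letter $C$ denotes constants that do not depend on $n$ and $N$.

We use the following facts \cite[Chapters I and IV]{ST}, \cite{BR}. Let $S_t=\supp\mu_t$. For a suitable constant $\ell_t$, the function
\[
G_t=U[t\mu_t]+\ell_t
\]
is continuous on $\C$, and $G_t\le V/2$ on $\R$ with equality on $S_t$. These conditions characterize $\mu_t$. The measures $t\mu_t$ increase with $t$. We write $G=G_1$, so that $Q=V/2-G$.

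The maximum principle in $\C\setminus S_t$ shows, for $v$ subharmonic on $\C$, that
\begin{equation}\label{dom}
v\le t\log|z|+O(1)\text{ at }\infty,\quad v\le V/2\text{ on }S_t\quad\Longrightarrow\quad v\le G_t .
\end{equation}
It follows that $G_t(z)$ is nondecreasing and concave in $t$. Choose $J=[-\Lambda/2,\Lambda/2]$, with $\Lambda\ge2+6\delta$, so large that
\begin{equation}\label{tail}
G_2(x)\le V(x)/2-\log(2+|x|)\qquad\text{for }x\in\R\setminus J .
\end{equation}
Then $S_t\subset J$ for $t\le2$. Let $\Omega$ be the modulus of continuity of $V$ on $[-\Lambda,\Lambda]$, and put
\[
\cE=\cE(N)=\min_{0<r\le1/2}\big(N\Omega(r)+Nr+\log(1/r)\big).
\]
Take $r=e^{-\eta m}$ with $\eta>0$ arbitrary. Since $N=m^{\gamma+1}$, condition \eqref{reg} gives
\begin{equation}\label{Esmall}
\cE=o(m).
\end{equation}
This is the only way in which \eqref{reg} is used. Let $h_N=r^2$, where $r$ attains the minimum. Then $\log(1/h_N)\le2\cE$ and $N\Omega(h_N)\le\cE$.

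\begin{lemma}\label{poisson}
If $\frac12\le t\le2$, $x\in J$ and $|z-x|\le h_N$, then $NG_t(z)\le NV(x)/2+C\cE$.
\end{lemma}
\begin{proof}
For real $y$ with $|y-x|\le r$ we have $G_t(y)\le V(x)/2+\Omega(r)$. This settles the case of real $z$. For nonreal $z$, the value $G_t(z)$ is the Poisson integral of $G_t|_\R$. Where $|y-x|>r$, the Poisson kernel is at most $4r^2/(y-x)^2$, and $G_t(y)-V(x)/2\le C\log(2+|y|)$. Hence $G_t(z)\le V(x)/2+\Omega(r)+Cr$.
\end{proof}

\begin{lemma}\label{BM}
Let $t=n/N\in[\frac12,2]$, $\deg P\le n$ and $\int_J|P|^2e^{-NV}dx\le1$. Then $\log|P|\le NG_t+C\cE$ on $\C$.
\end{lemma}
\begin{proof}
Let $M=\max_J|P|e^{-NV/2}$ be attained at $x_0$. By \eqref{dom}, $|P|\le Me^{NG_t}$. By Lemma \ref{poisson}, $|P(z)|\le e^{C\cE}|P(x_0)|$ for $|z-x_0|\le h_N$. Schwarz's lemma gives $|P(x)|\ge|P(x_0)|/2$ for $|x-x_0|\le h_Ne^{-C\cE}/4$. Integrating over these $x\in J$, we get $M^2e^{-C'\cE}\le1$.
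\end{proof}

\begin{lemma}\label{atom}
Let $\nu$ be a finite positive measure on $J\setminus(-\delta,\delta)$ without atoms. There is a real polynomial $B$, positive on $I_0$ and of degree at most $\nu(\R)$, such that $\beta=\log|B|-U[\nu]$ satisfies $\|\beta\|_{C^2(I_0)}\le C$ and
\[
\beta(x)\le C\log\frac{2+|x|}{h}+\int\log^+\frac h{|x-y|}\,d\nu(y)\qquad(x\in\R,\ 0<h\le\tfrac12).
\]
Here $C$ depends only on $J$ and $\delta$.
\end{lemma}
\begin{proof}
For integers $1\le j\le\nu(\R)$, let $x_j$ be the least point with $\nu((-\infty,x_j])=j$. Put $B=\pm\prod(x-x_j)$ and $\xi=\sum\delta_{x_j}-\nu$, so that $\beta=U[\xi]$. The distribution function of $\xi$ is bounded by $1$. Hence
\[
\Big|\int\varphi\,d\xi\Big|\le\sup_J|\varphi|+\mathrm{Var}_J\,\varphi
\]
for Lipschitz $\varphi$. For the first claim take $\varphi(y)=\partial_x^j\log|x-y|$ with $j\le2$, replaced by a linear interpolant on $(-\delta,\delta)$. For the second take $\varphi(y)=\log\max(|x-y|,h)$, and use $\log|x-y|=\varphi(y)-\log^+(h/|x-y|)$.
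\end{proof}

For $t\ne1$ define
\[
\sigma_t=\frac{t\mu_t-\mu}{t-1},\qquad D_t=\frac{G_t-G}{t-1}=U[\sigma_t]+b_t ,
\]
where $b_t=(\ell_t-\ell_1)/(t-1)$. Each $\sigma_t$ is a probability measure. The functions $D_t$ are nonnegative, and by concavity they are nonincreasing in $t$.

\begin{proposition}\label{derivative}
As $t\to1\pm$ we have $\sigma_t\to\sigma_\pm$ weakly and $b_t\to b_\pm$. With $D_\pm=U[\sigma_\pm]+b_\pm$, the following hold.
\begin{itemize}
\item[\rm(a)] $0\le D_\pm\le D_{1/2}$, and $G_t\le G+(t-1)D_\pm$ when $\pm(t-1)\ge0$.
\item[\rm(b)] $D_\pm=0$ on $\Sigma\cap(-3\delta,3\delta)$. On $(-3\delta,3\delta)$ the measure $\sigma_\pm$ has density $w_\pm(x)|x|^{\kappa-1}1_\Sigma(x)$, where $w_\pm(x)$ is real analytic and $w_\pm:=w_\pm(0)>0$. In case {\rm(E)}, $D_\pm(x)=2\pi w_\pm x^{1/2}+O(x^{3/2})$ as $x\downarrow0$.
\item[\rm(c)] On $\{\delta/4\le|x|\le2\delta\}$, the measure $\sigma_t$ has a density for $t$ near $1$, and it converges uniformly to that of $\sigma_\pm$.
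\item[\rm(d)] $\sigma_+$ is the equilibrium measure of the set $S^*$. If $S$ is a finite union of intervals on which $\mu$ has an almost everywhere positive density, then $\sigma_-$ is the equilibrium measure of the set $S$.
\end{itemize}
\end{proposition}
\begin{proof}
The functions $D_t$ converge monotonically as $t\to1\pm$, and they lie between $0$ and $D_{1/2}$. A measure on $J$ is determined by the gradient of its potential off $\R$. So $\sigma_t$ and $b_t$ converge, and $D_t\to D_\pm$ off $\R$. This gives (a) off $\R$. It extends to $\R$ because potentials of measures on $\R$ are continuous along vertical lines.

We next record that
\begin{equation}\label{miss}
\text{a compact set disjoint from $S^*$ misses $S_t$ for $t$ near $1$},
\end{equation}
since $V/2-G_t\ge Q-|t-1|D_{1/2}$.

Let $x_0\in\Sigma$ with $0<|x_0|<3\delta$. We claim that $D_t=0$ on a fixed real neighborhood of $x_0$ for all $t$ near $1$. For $t>1$ this follows from $G\le G_t\le V/2$, which gives $D_t=0$ on all of $S^*$. For $t<1$, choose $\varrho>0$ such that $\psi$ is bounded below on $[x_0-2\varrho,x_0+2\varrho]$. Let $\Xi$ be the average, over $\lambda\in[1,2]$, of the Green functions with pole at $\infty$ of the complements of $[x_0-\lambda\varrho,x_0+\lambda\varrho]$. Its Riesz measure has a bounded density, so $G-(1-t)\Xi$ is subharmonic for $t$ near $1$. By \eqref{dom}, $D_t\le\Xi$. As $\Xi=0$ on $[x_0-\varrho,x_0+\varrho]$, the claim follows.

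By Schwarz reflection, the functions $D_t|_{\C_+}$ extend to a uniformly bounded family of harmonic functions near $x_0$. So the densities $\pi^{-1}\partial_yD_t(x+i0)$ converge uniformly near $x_0$. Together with \eqref{miss}, this proves (c).

It also shows that $D_\pm$ is bounded and harmonic in $\{|z|<3\delta\}\setminus\Sigma$, with boundary value zero on $\Sigma\setminus\{0\}$. Reflect $D_\pm(z)$ in case (I), and $D_\pm(z^2)$ in case (E). The singularity at $0$ is removable. We obtain $D_\pm=\operatorname{Im}\phi(z)$ for $z\in\C_+$ in case (I), and $D_\pm=\operatorname{Re}\phi(\sqrt z)$ in case (E). Here $\phi$ is analytic, real on $\R$, and odd in case (E). By Hopf's lemma $\phi'(0)>0$. This gives (b), with $w_\pm=\kappa\phi'(0)/\pi$.

For (d), write $g_A$ for the Green function of $\C\setminus A$ with pole at $\infty$. For $t>1$ we have $D_t=0$ on $S^*$, so $D_+\le g_{S^*}$ off $\R$. By \eqref{miss}, $D_+$ is a nonnegative harmonic function off $S^*$ with a logarithmic pole, so $D_+\ge g_{S^*}$ there. For $t<1$ we have $D_-\le D_t=0$ on $S_t$, and $\mu(S_t)\ge t$. Thus $D_-=0$ $\mu$-almost everywhere. Under the stated assumption, the Poisson formula shows that $D_-$ tends to zero at interior points of $S$. It is also locally bounded and harmonic off $S$, so it equals $g_S$.
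\end{proof}

\section{Hardy Spaces Associated with the Limiting Kernels}

\subsection{Compactness}

If $F\in\cN(\theta)$, then $Fe^{i\theta}$ and $Fe^{-i\theta}$ are orthogonal. Computing the norm of their difference gives
\begin{equation}\label{sin}
\|F\|^2=2\|F\sin\theta\|^2\le2\int_{\{\theta\ne0\}}|F|^2\,du .
\end{equation}

Let $\nu$ be a compactly supported signed measure without atoms. Its \emph{phase} is the function $\theta$ with $\theta(0)=0$ and $d\theta=\pi\,d\nu$. The functions
\[
A^\pm_\nu(z)=\exp\Big(\int\log(z-y)\,d\nu(y)\mp i\pi\nu((0,\infty))\Big),\qquad z\in\C_\pm,
\]
are analytic and have modulus $e^{U[\nu]}$. Their boundary values are $e^{U[\nu]\mp i\theta}$. Hence, for a polynomial $P$,
\begin{equation}\label{member}
|P(z)|e^{-U[\nu](z)}\le\frac{\mathrm{const}}{1+|z|}\ \text{ on }\C\quad\Longrightarrow\quad Pe^{-U[\nu]}\in\cN(\theta).
\end{equation}

We say that $\theta_n\to\theta$ \emph{regularly} if $\theta_n(0)=0$, $\theta_n\to\theta$ pointwise, and for each $R$ the functions $\theta_n$ are, for large $n$, absolutely continuous on $[-R,R]$ with derivatives bounded in $L^{3/2}(-R,R)$.

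\begin{lemma}\label{compact}
Let $\theta_n\to\theta$ regularly, and let $F_n\in\cN(\theta_n)$ be bounded in $L^2$. Then $F_n$ is continuous on any given bounded interval for large $n$, and a subsequence converges weakly and locally uniformly to an element of $\cN(\theta)$.
\end{lemma}
\begin{proof}
Fix $R$, and let $d\nu_n=\pi^{-1}\theta_n'1_{(-R,R)}du$. By H\"older's inequality, the potentials $U[\nu_n]$ are locally uniformly bounded and equicontinuous on $\C$. The functions $(F_ne^{\pm i\theta_n})A^\pm_{\nu_n}$ are analytic in $\C_\pm$, and on $(-R,R)$ they have the same boundary values $F_ne^{U[\nu_n]}$. By Morera's theorem they form one analytic function in the disk $|z|<R$. Its $L^2$ norm over the disk is bounded in $n$. The theorems of Montel and Arzel\`a--Ascoli now give a subsequence of $F_n$ that converges locally uniformly on $(-R,R)$.

A diagonal subsequence converges locally uniformly on $\R$, and hence weakly, to some $F$. Then $F_ne^{\pm i\theta_n}\to Fe^{\pm i\theta}$ weakly, so $F\in\cN(\theta)$.
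\end{proof}

Taking $\theta_n=\theta_s$, we see that $\cN(\theta_s)$ consists of continuous functions and has bounded point evaluations. The function $W_s$ is bounded below and vanishes where $\theta_s\ne0$. So $\|Fe^{-W_s}\|\asymp\|F\|$ on $\cN(\theta_s)$, by \eqref{sin}. Thus $\cH_s$ is closed and has a reproducing kernel. This kernel is real and symmetric, because $\cH_s$ is invariant under complex conjugation.

\subsection{Approximation by polynomials}

\begin{proposition}\label{approx}
Let $\rho_n$ be real functions supported on compact intervals $\Delta_n\ni0$ whose left endpoints tend to $-\infty$, and let $d_n=\int\rho_n\,du$ be integers. Suppose that the phases $\theta_n$ of $\rho_n\,du$ converge regularly to $\theta$. Suppose also that for some $R\ge1$ we have $\rho_n(u)\asymp|u|^\alpha$ on $\Delta_n\setminus[-R,R]$, uniformly in $n$. Put $H_n=U[\rho_n\,du]$.
\begin{itemize}
\item[\rm(a)] $\cN(\theta)$ contains a function with $|F(u)|\asymp(1+|u|)^{-1}$ on $\R$.
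\item[\rm(b)] For each $F\in\cN(\theta)$ there are polynomials $p_n$ with $\deg p_n<d_n$ and $p_ne^{-H_n}\to F$ in $L^2(\R)$.
\end{itemize}
\end{proposition}
\begin{proof}
We first construct, for large $n$, polynomials $E_n$ of degree $d_n$ with $E_n(i)=0$ and
\begin{equation}\label{sinetype}
|E_n|\asymp e^{H_n}\quad\text{on }\R,\text{ uniformly in }n .
\end{equation}
Fix a large $R'>R$. From both ends of $\Delta_n$, cut off consecutive intervals $T_j$ of $\rho_n$-mass one, for as long as they stay outside $[-R',R']$. The remaining interval $T_0$ is uniformly bounded. Its mass $d$ is a bounded integer, and $d\ge1$ if $R'$ is large enough. Let $T_j$ have length $l_j$ and center of mass $y_j$, and put
\[
E_n(z)=(z-i)^d\prod_{j\ne0}(z-y_j-il_j).
\]
The difference $d\log|x-i|-\int_{T_0}\log|x-y|\rho_n(y)dy$ is uniformly bounded on $\R$. For bounded $x$ this follows from H\"older's inequality, and for large $x$ from the equality of the masses. For $j\neq0$ we have $\rho_n\asymp1/l_j$ on $T_j$, and therefore
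\[
\Big|\log|x-y_j-il_j|-\int_{T_j}\log|x-y|\rho_n(y)\,dy\Big|\le\frac{Cl_j^2}{l_j^2+(x-y_j)^2}.
\]
Indeed, if $|x-y_j|\le2l_j$, both terms are $\log l_j+O(1)$. Otherwise we expand around $y_j$, and the linear term integrates to zero. With $l(y)=(1+|y|)^{-\alpha}$, the sum of the right-hand sides is at most
\[
C\int_\R\frac{l(y)\,dy}{l(y)^2+(x-y)^2}.
\]
This is bounded in $x$, since $l(y)\asymp l(x)$ for $|y-x|\le1$, and $l\le1$ everywhere. This proves \eqref{sinetype}.

By \eqref{member}, $E_n(u)e^{-H_n(u)}/(u-i)\in\cN(\theta_n)$. So (a) follows from \eqref{sinetype} and Lemma \ref{compact}.

For (b), let $A^\pm_n$ be the functions $A^\pm_\nu$ for $d\nu=\rho_n\,du$, and put
\[
q_n=2iF\sin(\theta-\theta_n)\,e^{H_n}/E_n .
\]
By \eqref{sinetype} and dominated convergence, $\|q_n\|\to0$. Write $q_n=q_n^+-q_n^-$ with $q_n^\pm\in H^2_\pm$, and define
\[
p_n=(Fe^{\pm i\theta})A_n^\pm-E_nq_n^\pm\qquad\text{in }\C_\pm .
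\]
The two boundary values agree, by the choice of $q_n$, so $p_n$ is entire. Moreover $p_n/(z\pm i)^{d_n}\in H^2_\pm$. By the mean value property $p_n$ has polynomial growth. So it is a polynomial, and its degree is less than $d_n$. On $\R$,
\[
p_ne^{-H_n}=Fe^{i(\theta-\theta_n)}-E_ne^{-H_n}q_n^+ ,
\]
which tends to $F$ in $L^2$.
\end{proof}

Truncations of $\theta_s'/\pi$ satisfy the hypotheses. So (a) holds for $\theta=\theta_s$, and $\cH_s\ne\{0\}$.

\begin{lemma}\label{strict}
If $s>0$, then $\K_s(u,u)>\K_0(u,u)$ for some $u$.
\end{lemma}
\begin{proof}
It suffices to show that $\cH_0\subsetneq\cH_s$. In case (I), let $0\ne F\in\cH_0$. Both $F$ and $e^{isu}F$ lie in $\cH_s$. If $\cH_s=\cH_0$, then by iteration $e^{ijsu}Fe^{-i\theta_0}\in H^2_-$ for all $j\ge1$. This forces $F=0$, a contradiction.

In case (E), the function $e^{-2s\sqrt z}$ is bounded in $\C_\pm$, with boundary values $e^{W_s-W_0\pm i(\theta_s-\theta_0)}$. This gives $\cH_0\subset\cH_s$. Let $F\in\cN(\theta_s)$ be as in Proposition \ref{approx}(a). Then $Fe^{-W_s}\notin\cH_0$, because $Fe^{2s\sqrt u}\notin L^2(0,\infty)$.
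\end{proof}

\section{Asymptotic Analysis of Weighted Polynomials}

The rescaled kernel $\ep K_{n,N}(\ep u,\ep v)$ is the reproducing kernel of
\[
\cP_n=\big\{u\mapsto\ep^{1/2}P(\ep u)e^{-NV(\ep u)/2}:\ \deg P<n\big\}\subset L^2(\R).
\]
We work along a sequence of pairs $(n,N)$ for which \eqref{Esmall} holds and $(n-N)/m\to L$.

For a real number $n'$, we write $(\sigma,D,b)$ for $(\sigma_+,D_+,b_+)$ if $n'\ge N$, and for $(\sigma_-,D_-,b_-)$ otherwise. Suppose that $(n'-N)/m\to L$. Then (I) or (E), together with Proposition \ref{derivative}(b), gives the following.
\begin{align}
&\text{The phase of $N\mu+(n'-N)\sigma$ at $\ep u$ tends regularly to $\theta_s(u)$.}\label{phaseconv}\\
&\big(NQ-(n'-N)D\big)(\ep u)\to W_s(u)\ \text{ locally uniformly.}\label{Wconv}
\end{align}
The left-hand side of \eqref{Wconv} is uniformly bounded below for $\ep u\in I_0$. Indeed, it vanishes on $\Sigma$, and it is at least $u^{\alpha+1}/C-Cu^{1/2}$ off $\Sigma$.

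\subsection{Limits of weighted polynomials}

\begin{proposition}\label{upper}
Every bounded sequence $f_n\in\cP_n$ has a subsequence that converges weakly and locally uniformly to an element of $\cH_s$.
\end{proposition}
\begin{proof}
Let $f_n$ have norm at most $1$ and come from the polynomial $P$. Take $n'=n$. Let $g$ and $\omega$ be the Green function and the equilibrium measure of the interval $\Sigma\cap[-\delta,\delta]$. Put $k_n=(m\cE)^{1/2}$, so that $\cE=o(k_n)$ and $k_n=o(m)$. Define
\[
\nu=N\mu+(n-N)\sigma+k_n\omega,\qquad \Gamma=NG+(n-N)D+k_ng .
\]
Then $\Gamma-U[\nu]$ is constant. By Lemma \ref{BM} and Proposition \ref{derivative}(a),
\begin{equation}\label{damped}
|P|e^{-\Gamma}\le e^{C\cE-k_ng}\qquad\text{on }\C .
\end{equation}
Let $F_n(u)=\ep^{1/2}(Pe^{-\Gamma})(\ep u)$, and let $\theta_n(u)$ be the phase of $\nu$ at $\ep u$. By \eqref{member}, $F_n\in\cN(\theta_n)$. By \eqref{phaseconv} and $k_n\ep^\kappa\to0$, we have $\theta_n\to\theta_s$ regularly.

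We now bound $\|F_n\|$. On $\Sigma\cap[-2\delta,2\delta]$ we have $\Gamma\ge NV/2$, so this set contributes at most $1$ to $\int|P|^2e^{-2\Gamma}dx$. For $|x|\ge2\delta$ we have $g(x)\ge C^{-1}\log(2+|x|)$, so by \eqref{damped} this set contributes $o(1)$. In case (E) there remains the interval $(0,2\delta)$, on which the phase of $\nu$ is zero. Thus \eqref{sin} gives $\|F_n\|^2\le2+o(1)$.

Lemma \ref{compact} now applies to $F_n$. Finally, $f_n(u)=F_n(u)e^{(\Gamma-NV/2)(\ep u)}$, and the last factor tends to $e^{-W_s(u)}$ locally uniformly by \eqref{Wconv}.
\end{proof}

\subsection{Construction of weighted polynomials}

\begin{proposition}\label{lower}
Every $f\in\cH_s$ is the limit in $L^2(\R)$ of a sequence $f_n\in\cP_n$.
\end{proposition}
\begin{proof}
Write $f=Fe^{-W_s}$ with $F\in\cN(\theta_s)$. Our polynomial will be a product of three factors. Let $n'\in[n-m,n]$ be a real number, to be fixed in Step 4, and let $t=n'/N$. We have $|n'-N|\le Cm$ and $t\to1$, so the estimates in Steps 1--3 are uniform in $n'$.

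\emph{Step 1: splitting the measure.} Choose $a\in[-2\delta,-\delta]$ so that, with $I=[a,\delta]$, the first of the measures
\[
\nu_0=\big(N\mu+(n'-N)\sigma\big)\big|_I,\qquad \nu_1=n'\mu_t\big|_{\R\setminus I}
\]
has integer mass $d_n$. Put $\tau=(n'-N)(\sigma-\sigma_t)$ and $\Gamma=U[\nu_0+\nu_1]+N\ell_t$. (If $t=1$, all terms with a factor $n'-N$ are zero.) Since $n'\mu_t=N\mu+(n'-N)\sigma_t$, we have two formulas for $\Gamma$:
\[
\Gamma=NG_t+U[\tau|_I]=NG+(n'-N)(D+b_t-b)-U[\tau|_{\R\setminus I}].
\]
By Proposition \ref{derivative}, $\tau/m$ has bounded total variation and tends weakly to zero, and its density tends uniformly to zero on $\{\delta/4\le|x|\le2\delta\}$. So its restrictions to $|x|<\delta/4$ and to $|x|>2\delta$ also tend weakly to zero. It follows that
\begin{equation}\label{step1}
\begin{gathered}
\sup_{J\setminus I_0}|\Gamma-NG_t|=o(m),\qquad \|\Gamma-NG-(n'-N)D\|_{C^2(I_0)}=o(m),\\
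(\nu_0+\nu_1)(\R)=n'+o(m).
\end{gathered}
\end{equation}

\emph{Step 2: the factor away from the critical point.} Let $B$ and $\beta$ be given by Lemma \ref{atom} for $\nu_1$. For $x\in J$, Jensen's formula and Lemma \ref{poisson} give
\begin{align*}
\int\log^+\frac{h_N}{|x-y|}\,d\nu_1(y)&\le\frac N{2\pi}\int_0^{2\pi}G_t(x+h_Ne^{i\varphi})\,d\varphi-NG_t(x)\\
&\le NV(x)/2-NG_t(x)+C\cE .
\end{align*}
Hence $\beta+NG_t-NV/2\le C\cE$ on $J$. On $I_0$ put $\chi=\beta+\Gamma-NG-(n'-N)D$. By \eqref{Esmall} and \eqref{step1}, there are numbers $k_n\ge1$, independent of $n'$, with $k_n=o(m)$ and
\begin{equation}\label{step2}
\begin{gathered}
\beta+\Gamma-NV/2\le k_n\ \text{ on }J\setminus I_0,\qquad \|\chi\|_{C^2(I_0)}\le k_n,\\
d_n+\deg B\le n'+k_n .
\end{gathered}
\end{equation}

\emph{Step 3: the damping factor.} Let $j_1=\lfloor\Lambda|\chi'(0)|\rfloor$ and $j_2=\lceil C_1k_n\rceil$, and put
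\[
T(x)=e^{-\chi(0)}(1\mp x/\Lambda)^{j_1}(1-x^2/\Lambda^2)^{j_2},
\]
with the upper sign if $\chi'(0)\ge0$. Then $T>0$ on $J$. If the constant $C_1$ is large enough in terms of $\Lambda$ and $\delta$, then
\begin{align*}
\chi+\log T&\le|x|/\Lambda+(k_n/2-j_2/\Lambda^2)x^2\le1&&\text{on }I_0,\\
\log T&\le k_n+j_1/2-j_2\delta^2/(4\Lambda^2)\le-k_n&&\text{on }J\setminus I_0 .
\end{align*}
For fixed $u$ we also have $(\chi+\log T)(\ep u)=O(\ep+k_n\ep^2)\to0$. Finally, $\deg T\le C_2k_n$.

\emph{Step 4: the factor near the critical point.} Fix $n'=n-(C_2+1)k_n$, so that $(n'-N)/m\to L$. Let $\rho_n$ be the density of $\nu_0$ in the variable $u=x/\ep$. On $\Sigma\cap(I/\ep)$ it equals $N\ep\psi(\ep u)+O(|u|^{\kappa-1})$, and $N\ep\psi(\ep u)\asymp|u|^\alpha$. Together with \eqref{phaseconv}, this shows that Proposition \ref{approx} applies. Let $p_n$ be the polynomials it gives for $F$, and put
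\[
P(x)=\ep^{d_n-1/2}e^{N\ell_t}\,p_n(x/\ep)B(x)T(x).
\]
By \eqref{step2}, $\deg P<n'+k_n+C_2k_n=n$. Since $U[\nu_0](\ep u)=H_n(u)+d_n\log\ep$, the corresponding element of $\cP_n$ is
\[
f_n(u)=p_n(u)e^{-H_n(u)}M(\ep u),\qquad M=\operatorname{sgn}(B)\,Te^{\beta+\Gamma-NV/2}.
\]
On $J\setminus I_0$ we have $|M|\le1$. On $I_0$ we have $M=Te^{\chi}e^{-NQ+(n'-N)D}$. So $M$ is uniformly bounded on $J$, and $M(\ep u)\to e^{-W_s(u)}$ by \eqref{Wconv}. By dominated convergence, $f_n1_{J/\ep}\to f$ in $L^2$.

In particular $\int_J|P|^2e^{-NV}dx$ is bounded. Lemma \ref{BM} and \eqref{tail} then give $|P|e^{-NV/2}\le e^{C\cE}(2+|x|)^{-N}$ on $\R\setminus J$. So this set contributes $o(1)$ to the norm.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{painleve}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $v_n\to v$, and put $\varphi_n(u)=\ep K_{n,N}(\ep u,\ep v_n)$. By Proposition \ref{upper}, point evaluations on $\cP_n$ are bounded uniformly in $n$ on compact sets. So $\|\varphi_n\|$ is bounded, and every subsequence has a further subsequence along which $\varphi_n\to\varphi\in\cH_s$ weakly and locally uniformly.

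Let $f\in\cH_s$, and take $f_n\to f$ as in Proposition \ref{lower}. By Proposition \ref{upper}, this convergence is also locally uniform. Therefore
\[
\langle f,\varphi\rangle=\lim\langle f_n,\varphi_n\rangle=\lim f_n(v_n)=f(v),
\]
which means that $\varphi=\K_s(\cdot,v)$. Thus $\ep K_{n,N}(\ep u_n,\ep v_n)\to\K_s(u,v)$ whenever $u_n\to u$ and $v_n\to v$. This is the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{painleve}]
By Theorem \ref{main} and \eqref{dilation}, the limit exists and is the reproducing kernel of $\cN(\theta)$, with $\theta$ as in \eqref{thetak} and the stated value of $s$. It remains to compute this kernel.

The restriction of $\Psi$ to the two sectors that meet the real line extends to an entire matrix function with determinant $1$. Let $X$ and $Y$ be its columns. The jump conditions give $\Psi=(X+Y,\,Y)$ above $\Sigma_1$ and $\Psi=(X,\,X+Y)$ below $\Sigma_2$. In particular $\Phi=X+Y$.

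By condition (c), $Ye^{-i\theta}$ is bounded in $\C_+$ and $Xe^{i\theta}$ is bounded in $\C_-$. Next, $\Phi e^{i\theta}$ is bounded above $\Sigma_1$. Between $\R$ and $\Sigma_1$ it equals $Xe^{i\theta}+(Ye^{-i\theta})e^{2i\theta}$, which is bounded because $\operatorname{Im}\theta\ge0$ there for large $|\zeta|$. So $\Phi e^{i\theta}$ is bounded in $\C_+$, and likewise $\Phi e^{-i\theta}$ is bounded in $\C_-$. It follows that, for real $v$, the entire function
\[
u\mapsto K^{(k)}(u,v;s)=\frac{\det(\Phi(v),\Phi(u))}{2\pi i(u-v)}
\]
belongs to $\cN(\theta)$.

Let $F\in\cN(\theta)$. It is entire, since $\theta$ is. The entries of $FY$ lie in $H^2_+$, and those of $FX$ lie in $H^2_-$. We split $\Phi(u)=Y(u)+X(u)$ and apply the Plemelj formula to each term, which gives
\[
\int_\R F(u)K^{(k)}(u,v;s)\,du=\frac{F(v)}2\Big(\det(\Phi,Y)-\det(\Phi,X)\Big)(v)=F(v).
\]
As $\cN(\theta)$ is invariant under conjugation, $K^{(k)}$ is its reproducing kernel.
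\end{proof}

\section{Proof of Theorem \ref{sharp}}

\subsection{The modulus of continuity}

We place half of the equilibrium measure on a Cantor set and make the potential rise sharply off that set. Along a subsequence this pushes a number of order $m$ of the eigenvalues away from the Cantor set, which changes $s$.

\emph{The potential.} Let $\mu^1$ be a probability measure on $\Sigma\cap[-1,1]$ with a bounded density, equal to $2c_\pm|x|^\alpha/\pi$ for $x\in\Sigma$ near $0$. Let $Q^1\ge0$ be locally Lipschitz, zero on $\Sigma\cap[-1,1]$, and equal to $x^2$ for $|x|\ge2$. In case (E) let $Q^1=2c_+x^{\alpha+1}/(\alpha+1)$ for small $x>0$. The potential $V^1=2U[\mu^1]+2Q^1$ is locally H\"older continuous and has equilibrium measure $\mu^1$.

Let $\mathcal C$ be the union of the middle-thirds Cantor sets of $[5,6]$ and $[-6,-5]$, and let $\mu^2$ be its natural symmetric probability measure. With $d=\log2/\log3>\frac12$, we have
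\[
\mu^2([x-r,x+r])\le Cr^d,\qquad|\{x:\dist(x,\mathcal C)<r\}|\le Cr^{1-d}\qquad(0<r\le1).
\]
In particular $U[\mu^2]$ is H\"older continuous with exponent $\frac12$.

The function $\phi_0(r)=(\log1/r)^{-\gamma}$ is concave on $(0,e^{-\gamma-1}]$. Choose increasing integers $N_j$ such that $r_j=\exp(-N_j^{1/(\gamma+1)})$ satisfies $r_1\le e^{-\gamma-1}$ and $\phi_0(r_{j+1})\le r_j$. Let $\phi$ be the piecewise linear interpolant of $\phi_0/\phi_0(r_1)$ at the points $r_j$, with $\phi(0)=0$ and $\phi=1$ on $[r_1,\infty)$. It is concave and nondecreasing. Define
\[
V=U[\mu^1]+U[\mu^2]+Q^1\,\phi(\dist(\cdot,\mathcal C)).
\]
Then $\mu=(\mu^1+\mu^2)/2$ and $Q=\frac12Q^1\phi(\dist(\cdot,\mathcal C))$. So \eqref{growth} holds, and so does (I) or (E). On compact sets,
\[
\Omega(r)\le C\big(r^{1/2}+\phi(r)\big)=O(\phi_0(r)).
\]
In case (I) with $\alpha$ even and $c_+=c_-$, the density of $\mu^1$ is a polynomial near $0$, so $V$ is real analytic there.

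\emph{First subsequence.} Take $n=N=\lfloor1/r_j\rfloor$. We have $\phi(r_j^2)\le\phi(r_{j+1})+r_j\le Cr_j$. The choice $r=r_j^2$ gives $\cE(N)=O(\log N)$. So \eqref{Esmall} holds, and along this subsequence the rescaled kernel tends to $\K_0$.

\emph{Second subsequence.} Take $n=N=N_j$. Then $r_j=e^{-m}$ and $N\phi(r_j)\ge m$. Let $k=\eta m$, where $\eta>0$ is small and fixed. We apply Section 5 to $V^1$, with $\lfloor(N+k)/2\rfloor$ and $N/2$ in place of $n$ and $N$. By \eqref{dilation}, in the variable $u=x/\ep$ the limit space is $\cH_s$, with the given $c_\pm$ and some $s>0$. So for each $f\in\cH_s$ there are polynomials $P^1$ of degree less than $(N+k)/2$ such that
\[
\ep^{1/2}(P^1e^{-NV^1/4})(\ep u)\to f(u)\qquad\text{in $L^2$ and locally uniformly.}
\]
Let $B$ and $\beta$ be given by Lemma \ref{atom} for $\nu=(N/2-k)\mu^2$, with $J=[-6,6]$ and $\delta=4$. Put
\[
M=\mathrm{const}\cdot B\,(1-x^2/4)^{\lfloor k/4\rfloor}e^{-NU[\mu^2]/2},\qquad P=P^1Me^{NU[\mu^2]/2},
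\]
where the constant makes $M(0)=1$. Then $P$ is a polynomial of degree less than $N$.

On $[-2,2]$ we have $Pe^{-NV/2}=P^1e^{-NV^1/4}M$. By the symmetry of $\mu^2$,
\[
0\le U[\mu^2](0)-U[\mu^2](x)=-\frac12\int\log(1-x^2/y^2)\,d\mu^2(y)\le\frac{x^2}{25}.
\]
Hence $\log M\le C+kx^2/25-\lfloor k/4\rfloor x^2/4\le C$ on $[-2,2]$, and $M(\ep u)\to1$ locally uniformly.

Now let $|x|>2$. Lemma \ref{atom} with $h=N^{-2}$ gives $|M|\le(2+|x|)^{Ck}$. Lemma \ref{BM} and Proposition \ref{derivative}(a), applied to $V^1$, give the same bound for $|P^1|e^{-NU[\mu^1]/2}$. These bounds hold for large $N$, with $C$ independent of $\eta$. Thus
\[
|P|e^{-NV/2}\le(2+|x|)^{2C\eta m}e^{-NQ}\qquad(|x|>2).
\]
The set where $\dist(x,\mathcal C)<r_j$ is bounded and has measure $O(e^{-(1-d)m})$. On the rest of $\{|x|>2\}$ we have $NQ\ge mx^2/2$. So for small $\eta$, $\int_{|x|>2}|P|^2e^{-NV}dx\to0$.

We have shown that $f$ is a limit of elements of $\cP_n$, both in $L^2$ and pointwise. The diagonal of a reproducing kernel is the supremum of $|f(u)|^2/\|f\|^2$, so
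\[
\liminf_{j\to\infty}\ \ep K_{N_j,N_j}(\ep u,\ep u)\ge\K_s(u,u).
\]
By Lemma \ref{strict}, this exceeds the limit along the first subsequence for some $u$. This proves part (a).\qed

\subsection{The local condition}

The ``if'' part of (b) is Theorem \ref{main}. For the converse, let $\theta_n(u)$ be the phase of $n\mu$ at $\ep u$. These functions are locally uniformly Lipschitz, so every subsequence has a further subsequence that converges regularly to some $\theta$. Section 5 and the proof of Theorem \ref{main} use the limit in \eqref{phaseconv} but not its explicit form. So along that subsequence the rescaled kernel tends to the reproducing kernel of $\cN(\theta)$, and $\cN(\theta)\neq\{0\}$ by Proposition \ref{approx}(a). If the kernels converge, any two limit points $\theta^1,\theta^2$ therefore satisfy $\cN(\theta^1)=\cN(\theta^2)$.

Take $0\ne F\in\cN(\theta^1)$. Dividing $F$ by the inner factor of $Fe^{i\theta^1}$ keeps it in $\cN(\theta^1)$, so we may assume that $Fe^{i\theta^1}$ is outer. Then $e^{i(\theta^2-\theta^1)}$ is a unimodular quotient of an $H^2_+$ function by an outer function. Hence it lies in $H^\infty(\C_+)$. By symmetry its conjugate does too, so it is constant. Both phases are continuous and vanish at $0$, so $\theta^1=\theta^2$.

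It follows that $\theta_n(\pm1)$ converge. Since $\mu([0,h])$ and $\mu([-h,0])$ are monotone in $h$, and the ratio of consecutive values of $\ep$ tends to $1$, this gives (I).\qed

\end{document}
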